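# The stochastic thin-film equation: model estimates without irrationality, and local well-posedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gvalani and Tempelmayr estimated the renormalised model of the thin-film equation with thermal noise when the regularity exponent $\alpha$ is irrational. This excludes space-time white noise, and they left the construction of solutions open. We prove the model estimates for every $\alpha$ above their threshold, with logarithms only after an integer resonance. We then prove that the renormalised solutions of the Cauchy problem converge almost surely, locally in time, with a rate. Both results cover white noise in one space dimension. We also show that neither the threshold nor, for white noise, the logarithms can be removed.

## 1. Setting and results

We study
$$\partial_0u+\nabla\cdot(M(u)\nabla\Delta u)=\nabla\cdot\big(b(u)\zeta-h(u)\nabla u\big),\qquad \zeta=\rho_\varepsilon*\xi, \tag{1}$$
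where $h$ is a deterministic counterterm. The physical case is $M(u)=u^m$, $b=\sqrt M$, with $\xi$ white.

Write $x=(x_0,\bar x)\in\mathbb R^{1+d}$ and
$$|x|=|x_0|^{1/4}+\sum_{i\ge1}|x_i|,\qquad r\cdot x=(r^4x_0,r\bar x),\qquad D=d+4,\qquad \ell(r)=1+|\log r|.$$
Hölder seminorms $[\cdot]_\gamma$ and sizes of frequencies refer to $|\cdot|$. Derivatives and polynomials are graded by $|\mathbf k|=4k_0+k_1+\dots+k_d$. For a kernel $\varphi$ we put $\varphi_r(x)=r^{-D}\varphi(r^{-1}\cdot x)$. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$.

A kernel is *symmetric* if it is invariant under signed permutations $O$ of the space variables. A *mollifier* is a symmetric Schwartz function of integral 1.

Let $X$ be $\mathbb R^{1+d}$ or $\mathbb R\times\mathbb T^d$. Functions on the latter are viewed as periodic. Let $H_\alpha$ be the space of $\mathbb R^d$-valued distributions with norm $\||k|^{\alpha-3+D/2}\hat\eta\|_{L^2}$. In the periodic case $|k|$ is replaced by $1+|k|$.

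**Assumption A($\alpha$).** The noise $\xi$ is a random $\mathbb R^d$-valued tempered distribution on $X$. Its law is invariant under translations and under $\xi\mapsto O^T\xi(x_0,O\bar x)$. Every integrable smooth cylindrical functional $Y$ satisfies the spectral gap inequality
$$\operatorname{Var}Y\le C\,\mathbb E\|\partial Y\|^2,\qquad \|\partial Y\|:=\sup_{\|\eta\|_{H_\alpha}\le1}|\delta_\eta Y|,$$
where $\delta_\eta$ is the derivative in $\xi$ in direction $\eta$.

White noise in $d=1$ satisfies A($1/2$). Put $\alpha_*=\max\{0,(2-d)/4\}$.

### The model

We recall the objects of [GT]. The variables $\mathsf a_j,\mathsf b_j$ ($j\ge0$) stand for the Taylor coefficients of $1-M$ and $b$. The variables $\mathsf p_{\mathbf k}$ ($\mathbf k\ne0$) stand for those of a polynomial. Given $c\in\mathbb R[[\mathsf a,\mathsf b]]$, set
$$\mathsf D=\sum_j(j+1)(\mathsf a_{j+1}\partial_{\mathsf a_j}+\mathsf b_{j+1}\partial_{\mathsf b_j}),$$
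$$J(W)=-\nabla\Delta W+\sum_{j\ge0}\frac{W^j}{j!}\Big((\mathsf D^j\mathsf a_0)\nabla\Delta W+(\mathsf D^j\mathsf b_0)\zeta-(\mathsf D^jc)\nabla W\Big).$$

We identify a monomial with its multi-index $\beta$ and use four gradings:

- $n(\beta)$ is the number of factors $\mathsf b_j$.
- The *length* $\#\beta$ is the number of factors $\mathsf b_j$ or $\mathsf p_{\mathbf k}$.
- The *homogeneity* $|\beta|$ counts $\alpha$ for each $\mathsf b_j$ and $|\mathbf k|$ for each $\mathsf p_{\mathbf k}$.
- The *weight* counts $-j$ for $\mathsf a_j$, $1-j$ for $\mathsf b_j$, and $1$ for $\mathsf p_{\mathbf k}$.

Call $\beta$ *populated* if it is a single $\mathsf p_{\mathbf k}$, or if it has weight 1 and $n(\beta)\ge1$. A *model* consists of the following.

1. Series $\Pi_x$ supported on populated monomials, with smooth random functions as coefficients. The part with $n=0$ is $\sum\mathsf p_{\mathbf k}(\cdot-x)^{\mathbf k}$, and $\partial_0\Pi_{x\beta}=\nabla\cdot J(\Pi_x)_\beta$ when $n(\beta)\ge1$.
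2. Random algebra endomorphisms $\Gamma^*_{xy}$ that preserve such series and act on the part with $n=0$ by re-expansion of polynomials. They satisfy $\Pi_x=\Pi_x(y)+\Gamma^*_{xy}\Pi_y$, $\Gamma^*_{xy}\Gamma^*_{yz}=\Gamma^*_{xz}$ and $\Gamma^*_{xx}=\mathrm{id}$.

### Previous results

Gvalani and Tempelmayr [GT, Theorem 2.12], building on [LOTT], construct this model for isotropic noise and $\alpha\in(\alpha_*,1)\setminus\mathbb Q$. They prove (2) below with $\nu=0$. The recent multi-index estimates of [GaT], for a different equation, also assume irrationality. The tree-based theorem [HS] gives local estimates with a small loss in the exponent.

The existing pathwise solution theories concern other equations. There are a priori bounds for a quasilinear heat equation [OSSW], a multi-index theory for $\Phi^4$ [BOS], and local theories for second-order quasilinear equations [GH, BHK, BGN, BD].

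For the white-noise thin-film equation on an interval, Gess, Otto and Sauerbrey [GOS] construct a reversible Markov process by Dirichlet forms. Their result is global and allows degenerate mobilities. It concerns laws, requires the fluctuation-dissipation relation, and does not give a solution from every initial datum. To our knowledge, convergence of the solutions of (1) for white noise was open.

### New results

**Theorem 1.** Let $X=\mathbb R^{1+d}$, let $\alpha\in(\alpha_*,2)$ be arbitrary, and assume A($\alpha$). For every mollifier and every $\varepsilon>0$ there are a deterministic $c=\sum_{2\le n\le2/\alpha}c_n$ of weight 0, with $c_n$ of degree $n$ in $\mathsf b$, and a model such that
$$\|\Pi_{x\beta}(y)\|_p\le Cr^{|\beta|}\ell(r)^{\nu(\beta)},\qquad \|(\Gamma^*_{xy})_\beta^{\beta'}\|_p\le Cr^{|\beta|-|\beta'|}\ell(r)^{\nu(\beta)},\qquad r=|x-y|. \tag{2}$$
This holds for all populated $\beta,\beta'$ and all $p<\infty$, with $C$ independent of $x,y,\varepsilon$. The exponent is
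$$\nu(\beta)=\begin{cases}0&\text{if none of }\alpha,2\alpha,\dots,n(\beta)\alpha\text{ is an integer},\\ n(\beta)+\#\beta-1&\text{otherwise.}\end{cases}$$
The entry $(\Gamma^*_{xy}-\mathrm{id})_\beta^{\beta'}$ vanishes unless $|\beta'|<|\beta|$, or $|\beta'|=|\beta|$ and $n(\beta')<n(\beta)$. If $\xi$ and $-\xi$ have the same law, then $c_n=0$ for odd $n$.

For irrational $\alpha$ we have $\nu=0$ and strict triangularity, which recovers the estimates of [GT].

**Theorem 2.** Let $X=\mathbb R\times\mathbb T^d$, let $\alpha\in(\alpha_*,2)$, and assume A($\alpha$). Let $M>0$ and $b$ be smooth on an open interval $I$, and let
$$0<\gamma<\min\{\alpha,1\},\qquad 0<\kappa<\alpha-\max\Big\{\gamma,\ \alpha_*,\ \frac2{\lfloor2/\alpha\rfloor+1}\Big\}.$$
For every mollifier there are deterministic local counterterms $h_\varepsilon$ with the property below. Here *local* means that $h_\varepsilon(v)$ is a polynomial in $b(v)$ and finitely many derivatives of $M,b$ at $v$, with coefficients smooth in $M(v)$.

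Fix a compact interval $I_0\subset I$ and $A_0<\infty$. Almost surely there are $T>0$ and $C<\infty$ such that the following holds. For all $\varepsilon\in(0,1]$ and all smooth $u_0:\mathbb T^d\to I_0$ with $[u_0]_\gamma\le A_0$, equation (1) has a smooth $I$-valued solution $u^\varepsilon[u_0]$ on $[0,T]$, and
$$\|u^\varepsilon[u_0]-u^{\varepsilon'}[\tilde u_0]\|_{C^\gamma([0,T]\times\mathbb T^d)}\le C\big(\max\{\varepsilon,\varepsilon'\}^\kappa+\|u_0-\tilde u_0\|_{C^\gamma}\big). \tag{3}$$
This remains true if the two solutions use different mollifiers, with $T$ and $C$ depending on both.

Thus the solutions converge almost surely to a limit that does not depend on the mollifier. Since $\gamma$ may be small, (3) extends the limit to all Hölder continuous $I$-valued data. In particular, the theorem applies to $M(u)=u^m$, $b=\sqrt M$, white noise in $d=1$, and any strictly positive Hölder datum.

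**Proposition 3.** Let $d=1$ and let $\xi$ be the centred Gaussian noise on $\mathbb R^2$ with Cameron–Martin space $H_\alpha$. Whatever the counterterm, (2) fails for $0<\alpha\le\alpha_*=1/4$. For $\alpha=1/2$ it fails with $\nu=0$.

We do not claim that the exponents $\nu$ and $\kappa$ are optimal. Theorem 2 is local in time, and we do not identify its limit with the process of [GOS].

**Method.** We use a flow equation in the spirit of Polchinski, Kupiainen [K], Duch [Du] and Chandra–Ferdinand [CF], with an additive regulator as in Wetterich's renormalisation group. The use of the spectral gap through annealed duality comes from [LOTT]. Measuring the derivative in the noise in Lebesgue norms is inspired by [HS, BH]. Our regulator is causal and independent of the frozen mobility. This lets a Gronwall argument in the scale replace reconstruction and singular Schauder theory.

## 2. The regulated equation

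In Sections 2 and 3, $\zeta=\rho*\xi$ for a symmetric Schwartz function $\rho$. We regard $\mathsf z=(\mathsf a,\mathsf b)$ as real parameters with $\mathsf a_0<1$. The counterterm is $c=\sum_{n\ge2}c_n$. Each $c_n$ is smooth in $\mathsf a_0$, polynomial in finitely many other coordinates, and homogeneous of degree $n$ in $\mathsf b$. Put
$$L=\partial_0+(1-\mathsf a_0)\Delta^2,\qquad \mathcal N(W)=J(W)+(1-\mathsf a_0)\nabla\Delta W,$$
$$\|f\|^{N,w}_{x,r}=\max_{|\mathbf k|\le N}\sup_y\ r^{|\mathbf k|}|\partial^{\mathbf k}f(y)|\,(1+|y-x|/r)^{-w}.$$

Let $\mathcal O$ consist of the functions for which this norm is finite for some $w$ and all $N$. It contains $\zeta$. It is stable under products, derivatives, and convolution with kernels having all absolute moments.

Let $P(x)=P^0(x_0)P^1(\bar x)$, where $P^0\in C_c^\infty(0,1)$ is a probability density and $P^1$ is the standard Gaussian. The Fourier–Laplace symbol of $L+P*$ is
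$$\lambda+(1-\mathsf a_0)\Big(\sum_{i\ge1}k_i^2\Big)^2+\hat P^1(\bar k)\int P^0(t)e^{-\lambda t}dt,\qquad\operatorname{Re}\lambda\ge0.$$
The last term has modulus at most 1, so a zero would require $|\lambda|\le1$. In that case the last term has positive real part. Hence there are no zeros.

By Paley–Wiener, the fundamental solution $K$ of $L+P*$ is supported in $x_0\ge0$. Its Fourier transform is a smooth anisotropic symbol of order $-4$. A dyadic decomposition therefore shows that $K$ and its $\mathsf a_0$-derivatives are integrable, with all absolute moments finite. Also $K$ is symmetric and $\int K=1$. By scaling, $r^4K_r*$ inverts $L+r^{-4}P_r*$.

A dot denotes $r\partial_r$. Define $\Phi=K*P$ and $G_r=r^4K_r*\nabla\cdot$, and define $Q$ by $r\partial_r(r^{-4}P_r)=r^{-4}Q_r$. Then
$$r^4K_r*Lf=f-\Phi_r*f,\qquad \dot G_r=r^3\Psi_r*,\qquad\Psi=-\nabla(K*K*Q). \tag{4}$$
Both $\Phi$ and $\Psi$ are Schwartz.

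For $\phi\in\mathcal O$ define formal series by
$$W_r[\phi]=\phi+G_rF_r[\phi],\qquad F_r[\phi]=\mathcal N(W_r[\phi]). \tag{5}$$
Let $W_r^{n,m},F_r^{n,m}$ be the parts of degree $n$ in $\mathsf b$ and $m$ in $\phi$. We also view them as symmetric $m$-linear maps. Recursion on $n+m$ determines them uniquely, and $F^{0,0}=F^{0,1}=0$.

Since $\zeta$ is smooth, $W_r[\phi]\to\phi$ and $F_r[\phi]\to\mathcal N(\phi)$ coefficientwise as $r\to0$. Differentiating (5) in $r$ and in $\phi$, and using uniqueness, gives
$$\dot F_r[\phi]=F_r'[\phi]\big(\dot G_rF_r[\phi]\big),\qquad \dot W_r[\phi]=W_r'[\phi]\big(\dot G_rF_r[\phi]\big). \tag{6}$$
Thus $\dot F^{n,m}$ is a sum of compositions of $F^{n_1,m_1+1}$ with $F^{n_2,m_2}$, where $n_1+n_2=n$ and $m_1+m_2=m$. Because $F^{0,0}=F^{0,1}=0$, both indices precede $(n,m)$ lexicographically.

The series $U_r[f]:=W_r[K_r*f]$ is the unique formal solution of
$$\partial_0U-\nabla\cdot J(U)+r^{-4}P_r*U=r^{-4}f. \tag{7}$$
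It is causal: $U_r[f](x)$ depends on $f$ only through its values on $\{y_0\le x_0\}$. Differentiating (7) gives
$$\dot U_r[f]=-U_r'[f]\big(Q_r*U_r[f]+4f\big). \tag{8}$$
For a formal constant $t$, the binomial formula gives $e^{t\mathsf D}(J(W))=J(t+e^{t\mathsf D}W)$. Since $P$ does not depend on $\mathsf z$, uniqueness in (7) yields
$$U_r[f+t]=t+e^{t\mathsf D}U_r[f],\qquad J(U_r[f+t])=e^{t\mathsf D}\big(J(U_r[f])\big). \tag{9}$$

## 3. Stochastic estimates for the flow

For an $m$-linear map $T$ define
$$|T|^{N,w}_{x,r}=\sup\big\{|\langle T[\phi_1,\dots,\phi_m],\varphi\rangle|:\ \|\phi_i\|^{N,w}_{x,r}\le1,\ r^D\|\varphi\|_{x,r}^{N,-N}\le1\big\}.$$
The norms at $(x,r)$ and $(x',r')$ are comparable if $|x-x'|\le r$ and $r/2\le r'\le r$.

**Convention.** An estimate for $|T|_{x,r}$ means the following. For every $w\ge0$ and every $\mathsf z$-derivative of $T$, there is $N$ such that the estimate holds for that derivative in $|\cdot|_{x,r}^{N,w}$, locally uniformly in $\mathsf z$. We do not display $\mathsf z$-derivatives. By the Leibniz rule they produce finitely many terms of the same form.

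We use three facts about these norms.

**(F1) Composition.** For Schwartz $\Psi$ and every $N'$, testing against derivatives of $\Psi_r(y-\cdot)$ gives
$$\|\Psi_r*T[\phi_1,\dots,\phi_m]\|^{N',N}_{x,r}\lesssim|T|_{x,r}^{N,w}\prod_i\|\phi_i\|^{N,w}_{x,r}.$$
Hence, for $N_1\ge N_2\ge w$,
$$|T_1[\dots,\Psi_r*T_2[\dots]]|^{N_1,w}_{x,r}\lesssim|T_1|^{N_1,N_2}_{x,r}\,|T_2|^{N_2,w}_{x,r}.$$

**(F2) Averaging.** For $s\le r$ and $N'\ge\max\{N,mw+D+1\}$,
$$|T|^{N',w}_{x,r}\lesssim\int r^{-D}(1+|y-x|/r)^{-D-1}\,|T|_{y,s}^{N,w}\,dy.$$
To see this, write $\varphi=\int\varphi\,\chi_s(\cdot-y)\,dy$ with $\chi\in C_c^\infty$ of integral 1. At $(y,s)$ the integrand has test-function norm $\lesssim r^{-D}(1+|y-x|/r)^{-N'}$. Each $\phi_i$ has norm at most $(1+|y-x|/r)^w$ there.

**(F3) Fixed arguments suffice.** Let $\|Y\|_*$ be either $\sup_x\|Y(x)\|_p$ or the $L^q(X)$ norm of $x\mapsto\|Y(x)\|_p$. Put $\phi^{x,r}(y)=\phi(r^{-1}\cdot(y-x))$. Suppose that for every $w$ there is $N$ with
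$$\big\|\langle T[\phi_1^{x,r},\dots,\phi_m^{x,r}],r^{-D}\varphi^{x,r}\rangle\big\|_*\lesssim A\,\|\varphi\|^{N,-N}_{0,1}\prod_i\|\phi_i\|_{0,1}^{N,w}$$
for all deterministic arguments. Then $\||T|_{x,r}\|_*\lesssim A$.

For the proof choose $\chi\in C_c^\infty((-1,1)^{1+d})$ with $\sum_j\chi(\cdot-j)^2=1$. Expand each argument in the functions $\chi(y-j)e^{iky}$, where $j,k\in\mathbb Z^{1+d}$. For arguments of unit norm with $N$ large, the coefficients of $\phi_i$ are $O((1+|j|)^w)$ times any prescribed negative power of $1+|k|$. Those of $\varphi$ decay to any prescribed order in both indices. Apply the hypothesis with weight $w+D+1$ to these functions. The resulting series is summable, and the triangle inequality concludes.

We also need the moment form of the spectral gap inequality. Assumption A implies that linear functionals of $\xi$ have all moments. Their mean is zero by stationarity and reflection. Applying the inequality to $Y,Y^2,Y^4,\dots$ and using Hölder's inequality gives
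$$\|Y\|_p\lesssim|\mathbb EY|+\big\|\,\|\partial Y\|\,\big\|_p,\qquad p=2,4,8,\dots \tag{10}$$
for cylindrical polynomials.

By density, (10) extends to finite sums $\sum_j\langle\xi^{\otimes j},\Theta^j\rangle$ with Schwartz kernels $\Theta^j$. Each $\langle F_r^{n,m}[\phi],\varphi\rangle$ has this form. Indeed, it is a sum of multilinear forms in $\zeta$ that are continuous for every weight $w$, and $\|\rho(\cdot-z)\|^{N,w}_{0,1}\lesssim(1+|z|)^{-w}$.

Put $\Lambda=\infty$ on $\mathbb R^{1+d}$ and $\Lambda=1$ on $\mathbb R\times\mathbb T^d$. For $\alpha\in(\alpha_*,2)$ fix $q>2$ with
$$3-2\alpha<D/q<3-\alpha. \tag{11}$$
This is possible because $\alpha>\alpha_*$. Set $\nu_n=\lfloor n\alpha/2\rfloor$ if $2/\alpha\in\mathbb N$, and $\nu_n=0$ otherwise. Note that $\nu_{n_1}+\nu_{n_2}\le\nu_{n_1+n_2}$.

**Proposition 4.** Let $\alpha,\alpha'\in(\alpha_*,2)$. Assume A($\alpha'$), put $H=H_{\alpha'}$, and suppose $\|\rho*\eta\|_{H_\alpha}\le B\|\eta\|_H$ for all $\eta$. One can choose $c=\sum_{2\le n\le2/\alpha}c_n$ so that, for all $n,m$ and $r\le\Lambda$,
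$$\big\||F_r^{n,m}|_{x,r}\big\|_p\lesssim r^{n\alpha-3}\ell(r)^{\nu_n}, \tag{12}$$
$$\Big\|\big\||\delta_\eta F_r^{n,m}|_{x,r}\big\|_{p_1}\Big\|_{L^q(X,dx)}\lesssim r^{n\alpha-3+D/q}\ell(r)^{\nu_n}\|\eta\|_{L^{p_2}(\Omega;H)}. \tag{13}$$
Here $p<\infty$, $1\le p_1<p_2\le2$, and $\eta$ may be random. The same bounds hold for $\dot F$. The constants depend on $\rho$ only through $B$.

*Proof.* For $n=0$ the maps are deterministic and built from products, derivatives and $K_r*$. The bounds then follow by scaling to $r=1$. For $n\ge1$ we use lexicographic induction on $(n,m)$.

*Step 1: the bounds for $\dot F^{n,m}$.* These follow from (4), (6), (F1) and Hölder's inequality in $\Omega$. For (13), estimate the factor carrying $\delta_\eta$ by (13), with an exponent between $p_1$ and $p_2$. Estimate the other factor by (12).

*Step 2: proof of (13).* Let $n\ge2$. Then $F_0^{n,m}$ is deterministic, so $\delta_\eta F_r^{n,m}=\int_0^r\delta_\eta\dot F_s^{n,m}\,ds/s$. By (F2), Young's inequality and Step 1, the left side of (13) is at most a constant times
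$$\|\eta\|_{L^{p_2}(\Omega;H)}\int_0^rs^{n\alpha-3+D/q}\ell(s)^{\nu_n}\frac{ds}s.$$
The exponent of $s$ is positive by (11), which gives (13).

Let $n=1$. Move all products, derivatives and convolutions onto the test function. The pairing in (F3) becomes $\Theta_r*\zeta(x)$, with $\Theta$ independent of $x$ and $r$. Each Schwartz seminorm of $\Theta$ is bounded by a product of norms as in (F3).

Put $1/a=1/2-1/q$. The Hausdorff–Young and Hölder inequalities give
$$\|\Theta_r*\rho*\eta\|_{L^q}\lesssim\big\|\hat\Theta(r\cdot k)|k|^{3-\alpha-D/2}\big\|_{L^a}\|\eta\|_H\lesssim r^{\alpha-3+D/q}\|\eta\|_H.$$
The last step uses $D/q<3-\alpha$. The same computation with $1+|k|$ applies in the periodic case for $r\le1$. Minkowski's inequality, valid since $p_1\le q$, and (F3) yield (13).

*Step 3: the expectation and the choice of $c_n$.* We claim that
$$|\mathbb EF_r^{n,m}[\phi](y)|\lesssim r^{n\alpha-3}\ell(r)^{\nu_n}\quad\text{if }\|\phi\|_{y,r}^{N,w}\le1. \tag{14}$$
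For $n=1$ the left side vanishes, so let $n\ge2$.

The map $\mathbb E\dot F_s^{n,m}$ commutes with translations. Derivatives of its output therefore distribute onto its arguments. The Dirac mass is a finite sum of derivatives of compactly supported $C^N$ functions. Consequently Step 1 implies the pointwise bound
$$|\mathbb E\dot F_s^{n,m}[\phi_1,\dots,\phi_m](y)|\lesssim s^{n\alpha-3}\ell(s)^{\nu_n}\prod_i\|\phi_i\|^{N,w}_{y,s}. \tag{15}$$

Evaluate $\mathbb EF_s^{n,m}$ at $0$ on monomials of total degree at most 2. These do not involve time. By reflection symmetry, total degrees 0 and 2 give zero. For $\phi(y)=t+\sum_i\theta_iy_i$, symmetry under signed permutations shows that the part linear in $\theta$ equals $-\tau_s^{n,m}t^{m-1}\theta$ for a scalar $\tau_s^{n,m}$. Set $\tau^{n,0}=0$.

Let $s\le r$ and let $\phi$ be as in (14). Split $\phi$ into its Taylor terms of degrees 0, 1, 2 at $y$, and a remainder. In $\|\cdot\|^{N,w+3}_{y,s}$ these four pieces are $O((s/r)^j)$ for $j=0,1,2,3$. Hence (15) gives
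$$\mathbb E\dot F_s^{n,m}[\phi](y)=-\dot\tau_s^{n,m}\,\phi^{m-1}\nabla\phi(y)+O\big(r^{-3}s^{n\alpha}\ell(s)^{\nu_n}\big).$$
At $s=0$ we have exactly $F_0^{n,m}[\phi]=-\tau_0^{n,m}\phi^{m-1}\nabla\phi$. After integrating in $s$, (14) therefore reduces to
$$|\tau_r^{n,m}|\lesssim r^{n\alpha-2}\ell(r)^{\nu_n}. \tag{16}$$

Take $m=1$. Then $\tau_0^{n,1}=c_n$, while $F^{n,0}$ and $\dot F^{n,1}$ do not involve $c_n$. By (15), $|\dot\tau_s^{n,1}|\lesssim s^{n\alpha-2}\ell(s)^{\nu_n}$.

If $n\alpha=2$, the logarithm is absent from this last bound. Indeed, the only term of $\dot F^{n,1}$ with a factor of noise degree $n$ is $2F^{0,2}[\phi,\dot GF^{n,0}]$. It has mean zero because $\mathbb EF^{n,0}=0$.

Choose $c_n$ by requiring
$$\tau_\Lambda^{n,1}=0\ \text{ if }n\alpha<2,\qquad \tau_1^{n,1}=0\ \text{ if }n\alpha=2,\qquad c_n=0\ \text{ if }n\alpha>2. \tag{17}$$
Integration gives (16) for $m=1$, together with all $\mathsf z$-derivatives. In particular $c_n$ is smooth.

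For $m\ge2$, take $f=t+\sum_i\theta_iy_i$, so that $K_r*f=f$. By translation invariance, the part of $\mathbb EU_r[f]$ linear in $\theta$ is affine in $y$. So $\mathbb EF_r[f]$ and $\mathbb EJ(U_r[f])$ have the same linear part. Now (9) gives
$$\tau_r^{n,m}=\mathsf D^{m-1}\tau_r^{n,1}/(m-1)!,$$
and (16) follows from the case $m=1$.

*Step 4: proof of (12).* Let $Y$ be a pairing as in (F3), at a fixed point $x$. The norms at points within distance $r$ of $x$ are comparable. Thus (13) implies
$$|\mathbb E\delta_\eta Y|\lesssim r^{n\alpha-3}\ell(r)^{\nu_n}\|\eta\|_{L^{p_2}(\Omega;H)}\qquad\text{for all }p_2\in(1,2].$$
By duality this bounds every moment of $\|\partial Y\|$. By polarisation, (14) bounds $\mathbb EY$. Apply (10) and (F3). ∎

Induction in (17) shows that $c$ has weight 0, if $\phi$ is given weight 1. It also shows that odd $c_n$ vanish when $\xi$ and $-\xi$ have the same law.

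Finally let $|W|^\circ_{x,r}$ be the supremum of $|W[\phi_1,\dots,\phi_m](x)|$ over $\|\phi_i\|_{x,r}^{N,w}\le1$. For $n=0$ it is bounded, by scaling. Note that $\|\phi\|^{N,w}_{x,s}\le\|\phi\|^{N,w}_{x,r}$ for $s\le r$. For $n\ge1$, (6) and (F1) therefore give, pathwise,
$$|W_r^{n,m}|^\circ_{x,r}\lesssim\sum_{\substack{n_1+n_2=n\\m_1+m_2=m}}\int_0^r|W_s^{n_1,m_1+1}|^\circ_{x,s}\ s^3|F_s^{n_2,m_2}|_{x,s}\frac{ds}s. \tag{18}$$
Lexicographic induction yields
$$\big\||W_r^{n,m}|^\circ_{x,r}\big\|_p\lesssim r^{n\alpha}\ell(r)^{\nu_n}. \tag{19}$$

## 4. Proof of Theorem 1

Apply Proposition 4 to $\rho_\varepsilon$, with $\alpha'=\alpha$ and $B=\|\rho\|_{L^1}$. Taylor expand all objects, including $L$ and the kernels, at $\mathsf z=0$. By our convention the estimates hold for each coefficient. The integration and recentering arguments below adapt those of [LOTT, GT].

### Construction of $\Pi_x$

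The components with $n=0$ are prescribed. Suppose that all components of length less than $j$ are constructed, lie in $\mathcal O$, and satisfy (2). Let $\Pi$ be their sum. In length $j$ and for $n(\beta)\ge1$ we must solve
$$(L\Pi_x)_\beta=\nabla\cdot\mathcal N(\Pi)_\beta.$$

Put $\phi^r=\Pi-G_r\mathcal N(\Pi)$. Uniqueness in (5) gives
$$\mathcal N(\Pi)=F_r[\phi^r],\qquad G_r\mathcal N(\Pi)=W_r[\phi^r]-\phi^r. \tag{20}$$
The $\beta$-components of the right sides involve finitely many $\phi^r_{\beta'}$, all of length less than $j$.

If $n(\beta')\ge1$, then $\phi^r_{\beta'}=(\Phi_r*\Pi)_{\beta'}$ by (4). If $n(\beta')=0$, then $\phi^r_{\beta'}$ is a polynomial in $r$ and $\cdot-x$, homogeneous of degree $|\beta'|$. In both cases, for $w$ large and all $N$,
$$\big\|\|\phi^r_{\beta'}\|_{x,r}^{N,w}\big\|_p\lesssim r^{|\beta'|}\ell(r)^{\nu(\beta')}.$$
Inserting (12) and (19) into (20), we get for $|y-x|\le r$
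$$r^3\big\||\mathcal N(\Pi)_\beta|_{x,r}\big\|_p+\|(G_r\mathcal N(\Pi))_\beta(y)\|_p\lesssim r^{|\beta|}\ell(r)^{\nu'}. \tag{21}$$
Here $\nu'=0$ in the first case of the definition of $\nu(\beta)$. In the second case we may take $\nu'=\nu(\beta)-1$. Indeed, a term of type $(n',m)$ carries at most $\nu_{n'}+n(\beta)+\#\beta-2n'-m$ logarithms, and $\nu_{n'}+2\le2n'+m$.

Let $g^s=(\dot G_s\mathcal N(\Pi))_\beta$. By (F1) and (21), $\|g^s\|_{x,s}^{N,w}$ has $L^p$ norm $\lesssim s^{|\beta|}\ell(s)^{\nu'}$, for some $w$ and all $N$.

Let $T_s$ take the Taylor polynomial at $x$, of degree $<|\beta|$ if $s\le1$ and of degree $\le|\beta|$ if $s>1$. Define
$$\tilde\Pi_\beta=\int_0^\infty(1-T_s)g^s\,\frac{ds}s.$$
To estimate this at $y$, put $r=|y-x|$ and split it into three parts.

- The integral $\int_0^rg^s(y)\,ds/s$ equals $(G_r\mathcal N(\Pi))_\beta(y)$ and is bounded by (21).
- For $s\le r$, a Taylor term of degree $i$ has $L^p$ norm $\lesssim(r/s)^is^{|\beta|}\ell(s)^{\nu'}$. Here $i<|\beta|$, except that $i=|\beta|$ may occur for $1<s\le r$.
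- For $s\ge r$, the Taylor remainder obeys the same bound with $i$ the first omitted degree. Here $i>|\beta|$, except that $i=|\beta|$ may occur for $r\le s\le1$.

So $\|\tilde\Pi_\beta(y)\|_p\lesssim r^{|\beta|}\ell(r)^{\nu'}$, with one more factor $\ell(r)$ if $|\beta|\in\mathbb N$. This is the bound in (2).

The part $s\le1$ of the integral is $(G_1\mathcal N(\Pi))_\beta$ minus a polynomial. The part $s>1$ converges almost surely in $\mathcal O$, by the bound on $g^s$ and Taylor's formula. Thus $\tilde\Pi_\beta\in\mathcal O$.

It remains to check the equation. Let $R_\beta=(L\tilde\Pi-\nabla\cdot\mathcal N(\Pi))_\beta$. For $|\mathbf k|>|\beta|$, (4) and (21) give
$$\partial^{\mathbf k}R_\beta=-\lim_{s\to\infty}\partial^{\mathbf k}\big(\Phi_s*\nabla\cdot\mathcal N(\Pi)\big)_\beta=0.$$
So $R_\beta$ is a polynomial. Tested at any scale $r$ around $x$, it has $L^p$ norm $\lesssim r^{|\beta|-4}\ell(r)^{\nu(\beta)}$. Letting $r\to0$ and $r\to\infty$ shows that it is zero or homogeneous of degree $|\beta|-4$ about $x$. Taking $r=1$ bounds its coefficients.

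Let $\mathcal I$ denote integration in time from $x_0$. Define the new components of $\Pi_x$ as those of
$$\tilde\Pi-\sum_{i\ge0}\big(-(1-\mathsf a_0)\Delta^2\big)^i\mathcal I^{i+1}R.$$
They solve the equation. The correction is a homogeneous polynomial of degree $|\beta|$, so (2) persists. All operations preserve weight, so only populated components occur.

### Construction of $\Gamma^*_{xy}$

Consider families of series $(\mathsf q_{\mathbf k})_{\mathbf k\in\mathbb N_0^{1+d}}$ with $\mathsf q_{\mathbf k,\beta}=0$ unless $\beta$ is populated and $|\beta|\ge|\mathbf k|$. Each defines an algebra endomorphism
$$\Gamma f=\sum_i\frac{\mathsf q_0^i}{i!}\,(\mathsf D^if)\big(\mathsf a,\mathsf b,(\mathsf q_{\mathbf k})_{\mathbf k\ne0}\big).$$
For each $\beta$, only finitely many entries $\Gamma_\beta^{\beta'}$ are nonzero. Each is a finite combination of products of coefficients $\mathsf q_{\mathbf k_i,\beta_i}$ with
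$$\sum_i(|\beta_i|-|\mathbf k_i|)=|\beta|-|\beta'|,\qquad\sum_in(\beta_i)=n(\beta)-n(\beta'). \tag{22}$$
The map $\Gamma$ preserves populated series. As before (9), we have $\Gamma J(W)=J(\mathsf q_0+\Gamma W)$.

We determine $\mathsf q$ by induction on length from the requirement
$$\Pi_x=\mathsf q_0+\Gamma\Pi_y. \tag{23}$$
For any $\mathsf q$, both sides solve $\partial_0W=\nabla\cdot J(W)$ up to a polynomial in each component. Suppose (23) holds in lengths below $j$. The length-$j$ part of $\mathsf q$ enters the length-$j$ part of the right side only through $\sum_{\mathbf k}\mathsf q_{\mathbf k}(\cdot-y)^{\mathbf k}$.

Set that part of $\mathsf q$ to zero for the moment, and let $V$ be the length-$j$ part of the difference of the two sides. The components of $LV$ are polynomials. The symbol of $\partial_0+\Delta^2$ vanishes only at the origin, and $V_\beta$ is tempered. Induction on the power of $\mathsf a_0$ thus shows that $V_\beta$ is a polynomial. By (22) and the growth bound on $\Pi$, its degree is at most $|\beta|$. So (23) holds in length $j$ for exactly one choice:
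$$\mathsf q_{\mathbf k,\beta}=\partial^{\mathbf k}V_\beta(y)/\mathbf k!.$$

With $r=|x-y|$, we show inductively that
$$\|\mathsf q_{\mathbf k,\beta}\|_p\lesssim r^{|\beta|-|\mathbf k|}\ell(r)^{\nu(\beta)}. \tag{24}$$
If the factors of a product in $\Gamma_\beta^{\beta'}$ obey (24), the product has size $r^{|\beta|-|\beta'|}$ by (22). It carries at most $n(\beta)+\#\beta-n(\beta')-\#\beta'$ logarithms, and none in the first case of the definition of $\nu(\beta)$.

Hence $\|V_\beta(z)\|_p\lesssim r^{|\beta|}\ell(r)^{\nu(\beta)}$ for $|z-y|\le r$. Equivalence of norms on polynomials gives (24). The second bound in (2) follows for $\Gamma^*_{xy}:=\Gamma$.

Evaluating (23) at $y$ gives $\mathsf q_0=\Pi_x(y)$. Its part with $n=0$ is the re-expansion of polynomials. The composition $\Gamma\Gamma'$ is again of the above form, with data $\mathsf q_0+\Gamma\mathsf q_0'$ and $\Gamma\mathsf q'_{\mathbf k}$. Uniqueness in (23) therefore gives transitivity and $\Gamma^*_{xx}=\mathrm{id}$.

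Finally, a factor in (22) that raises neither $|\cdot|$ nor $n$ is the coefficient 1 of $\mathsf p_{\mathbf k}$ in $\mathsf q_{\mathbf k}$. This proves triangularity. ∎

## 5. Proof of Theorem 2

### Preliminaries

Modify $M,b$ outside a compact neighbourhood $I_1\subset I$ of $I_0$. We make them smooth on $\mathbb R$ and constant near infinity, with $M>0$. Let $\mathsf z(v)$ be the Taylor coefficients of $(1-M,b)$ at $v$. On functions of $\mathsf z(v)$ we have $\partial_v=\mathsf D$. We write $K^v,\Phi^v,U_r^{n,m}(v)$ for the corresponding objects.

Choose $\bar\alpha<\alpha-\kappa$ larger than the maximum in the statement. Then $0<\alpha-\bar\alpha<1$. Also $n\bar\alpha<2$ for $n\le2/\alpha$, and $n\bar\alpha>2$ for all other $n$.

We use Proposition 4 with target exponent $\bar\alpha$ and $H=H_\alpha$, so no logarithms occur. Condition (17) reads $\tau_1^{n,1}=0$ for $2\le n\le2/\alpha$, and does not depend on $\bar\alpha$. Define
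$$h(v)=c(\mathsf z(v)).$$
This counterterm is local, so on $I_1$ it is unaffected by the modification.

We use classical parabolic theory in the following form. For smooth $\zeta,h,u_0$, equation (1) has a unique smooth solution on a maximal interval. The solution depends smoothly on parameters, and it continues as long as its $C^\gamma$ norm is bounded. For the last point, read (1) as a linear equation with $C^\gamma$ coefficients. Freezing coefficients in the Schauder estimate for $Lu=\nabla\cdot f$ bounds $u$ in $C^{3+\gamma}$, and one then bootstraps in non-divergence form.

Fix $\gamma<\gamma_1<\min\{\bar\alpha,2\gamma\}$, and put
$$C_0=1+\sup_v\big(\|K^v*Q\|_{L^1}+\|\partial_vK^v*Q\|_{L^1}\big).$$
Choose integers $\sigma\ge2C_0$ and $\bar n\ge4\sigma/\gamma$. Set
$$w=4\bar n+4\sigma,\qquad\omega_r(x)=r^\gamma(r^4/x_0)^\sigma\quad(x_0>0).$$

For $N$ large, let $Z(\rho)$ be the least constant such that
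$$|\partial_v^jU_r^{n,m}(v)[f_1,\dots,f_m](y)|\le Z(\rho)\big((1+|y_0|)r^{\gamma_1}\big)^n\prod_i\|f_i\|_{y,r}^{N,w} \tag{25}$$
for all $v$, $y$, $r\le1$, $j\le2$, $n\ge1$ and $n+m\le\bar n$. For $n=0$ this bound holds with a deterministic constant. Define $Z'(\rho;\varrho)$ in the same way for the derivative of $U$ with respect to $\rho$ in direction $\varrho$.

**Lemma 5.** Write $\|\rho\|_{\rm op}$ for the norm of $\rho*:H_\alpha\to H_{\bar\alpha}$. If $\|\rho\|_{\rm op}\le B$, then
$$\mathbb EZ(\rho)\le C_B,\qquad\mathbb EZ'(\rho;\varrho)\le C_B\|\varrho\|_{\rm op}.$$

*Proof.* Use (12) for $F$, $\dot F$ and their $v$-derivatives, together with the fundamental theorem of calculus. It follows that the supremum of $|\partial_v^jF_{r'}^{n,m}(v)|_{y,r'}$ over $v$, $r'\in[r/2,r]$ and $|y-x|\le r$ has $L^p$ norm $\lesssim r^{n\bar\alpha-3}$.

Divide by $r^{-3}((1+|x_0|)r^{\gamma_1})^n$. Sum the $p$-th powers over dyadic $r\le1$ and over an $r$-net of $X$. For $n\ge1$ and $p$ large the sum has finite expectation, since $\gamma_1<\bar\alpha$. So
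$$|\partial_v^jF_r^{n,m}(v)|_{y,r}\le Yr^{-3}\big((1+|y_0|)r^{\gamma_1}\big)^n$$
for all $v,y,r$, where $Y$ has all moments. Inserting this into (18) bounds $Z$.

By induction from (17), $c_n$ and $U^{n,m}$ are continuous homogeneous polynomials of degree $n$ in $\rho$. If $\|\varrho\|_{\rm op}=1$, the derivative in direction $\varrho$ is a fixed linear combination of the values at $\rho+i\varrho$, $0\le i\le\bar n$. This bounds $Z'$. ∎

### An approximate mean value property

Let $u$ be a smooth solution on $[0,T]$, $T\le1$, with noise $\rho*\xi$ and the associated counterterm. Extend $u$ constantly in time outside $[0,T]$.

We allow $(u,\rho)$ to depend smoothly on a real parameter $\theta$. For a quantity $Y$ depending on $\theta$ and for $\mu>0$, put
$$|Y|_\mu=|Y|+\mu^{-1}|\partial_\theta Y|.$$
This norm is submultiplicative.

**Lemma 6.** Suppose that, at a given $\theta$,
$$[u]_\gamma\le A,\quad Z(\rho)\le A,\quad\|\partial_\theta u\|_\infty+[\partial_\theta u]_\gamma\le\mu,\quad Z'(\rho;\partial_\theta\rho)\le\mu.$$
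There are $r_0>0$ and $C_2$, depending only on $A$ and the fixed data, such that
$$\big|u(x)-\Phi_r^{u(x)}*u(x)\big|_\mu\le C_2\big(r^{\gamma_1}+\omega_r(x)\big)\qquad(0<x_0\le T,\ r\le r_0).$$

*Proof.* All sizes in this proof are measured in $|\cdot|_\mu$. The base value $v$ will always be a convex combination of two values of $u$, so $|\partial_\theta v|\le\mu$. By the chain rule, (25) then holds in $|\cdot|_\mu$ for $j\le1$, with a constant depending on $A$.

Define
$$\bar U_r(v)[f]=\sum_{1\le n+m\le\bar n}U_r^{n,m}(v)[f],\qquad S_r(v)=v+\bar U_r(v)[P_r*u-v],$$
and
$$e_r(x)=u(x)-S_r(u(x))(x).$$
The term $(n,m)=(0,1)$ equals $\Phi_r^v*u-v$. For $v=u(x)$, all other terms are $O(r^{\gamma_1})$ at $x$. It therefore suffices to bound
$$E:=\sup_{r\le r_0,\ 0<x_0\le T}|e_r(x)|_\mu/\omega_r(x).$$
Fix $x$, and write $v=u(x)$, $f=P_r*u-v$ and $\langle y\rangle=1+|y-x|/r$.

*Step 1: $E$ is finite.* In this step only, constants may depend on the smooth functions $u,\zeta,h$. Let $\tilde u$ be an extension of $u|_{[0,T]}$ with all derivatives bounded, depending smoothly on $\theta$. Let $\mathcal E$ be its residual in (1), which vanishes on $[0,T]$. Then $\tilde u-v$ solves (7), with the actual nonlinearities, for the source
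$$\tilde f=P_r*\tilde u-v+r^4\mathcal E.$$

Rescale by $r$ around $x$. The noise becomes $r^3\zeta$. The part $h_n=c_n(\mathsf z(\cdot))$ of the counterterm becomes $r^2h_n$, which is $O(r^{n\gamma})$ because $n\gamma\le2$. Both $\tilde u-v$ and $\tilde f$ are $O(r)$. These bounds hold in $\|\cdot\|^{N',w'}_{0,1}$ for some $w'$ and all $N'$.

Thus a term of total degree $j$ in the formal solution is $O(r^{j\gamma})$. Insert an expansion of $\tilde u-v$ with error $O(r^{j\gamma})$ into the fixed point form of (7), and Taylor expand the nonlinearities. This gives the next expansion, with error $O(r^{(j+1)\gamma})$. After $\bar n$ steps,
$$u(x)-v-\bar U_r(v)[\tilde f](x)=O(r^{(\bar n+1)\gamma})=O(\omega_r(x)).$$

It remains to replace $\tilde f$ by $f$. If $x_0\le2r^4$, this costs $O(r^\gamma)=O(\omega_r(x))$. Otherwise $\tilde f-f$ vanishes for $r^4\le y_0\le x_0$. By causality we may discard its values for $y_0>x_0$. On the remaining support, $\langle y\rangle^4\ge x_0/(2r^4)$. So $\tilde f-f$ is $O(\omega_r(x))$ in the norms with weight $w'+4\sigma$. The rescaled multilinear maps are bounded for every weight, and hence $E<\infty$.

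*Step 2: change of base value.* By (9),
$$(m+1)U^{n,m+1}[1,f,\dots,f]=\partial_vU^{n,m}[f]+1_{n=m=0}.$$
The derivative of $S_r$ therefore telescopes:
$$\partial_vS_r(v')=\sum_{n+m=\bar n}(\partial_vU_r^{n,m})(v')[P_r*u-v'].$$
For $v'$ between $u(x)$ and $u(y)$ we have $\|P_r*u-v'\|^{N,w}_{y,r}\le Cr^\gamma\langle y\rangle$. Also $1+|y_0|\le C\langle y\rangle^4$. By (25), a term of total degree $j$ is at most $C(r^\gamma\langle y\rangle^4)^j$ at $y$.

Put $g=u-S_r(v)$. Since $|u(y)-u(x)|_\mu\le Cr^\gamma\langle y\rangle$, we obtain
$$|g(y)|_\mu\le Cr^\gamma\langle y\rangle^{4\bar n},\qquad |g(y)-e_r(y)|_\mu\le Cr^{(\bar n+1)\gamma}\langle y\rangle^{4\bar n+1}.$$

If $(1-1/\sigma)x_0\le y_0\le x_0$, use the second bound and $\omega_r(y)\le4\omega_r(x)$. If $y_0<(1-1/\sigma)x_0$, use the first bound and $\langle y\rangle^4\ge x_0/(\sigma r^4)$. Together,
$$|g(y)|_\mu\le\big(4E+C\langle y\rangle^w\big)\,\omega_r(x)\qquad\text{for all }y_0\le x_0. \tag{26}$$

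*Step 3: the flow of the remainder.* We have $\dot f=Q_r*(u-v)+4f$. Truncating (8) gives
$$\dot e_r(x)=-\bar U_r'(v)[f](Q_r*g)(x)+O(r^{(\bar n+1)\gamma}), \tag{27}$$
where the prime is the derivative in $f$. The error consists of the terms $mU^{n,m}[f,\dots,f,Q_r*U^{n',m'}[f]]$ with $n+m-1+n'+m'>\bar n$. These are bounded as in Step 2.

By causality we may replace $g$ by $g1_{y_0\le x_0}$ in (27). The leading part of the main term is $(K^v*Q)_r*g(x)$. By (25), the rest is at most $Cr^\gamma\sup_y\langle y\rangle^{-w}|g(y)|_\mu$. Choose $r_0\le1$ so that this factor $Cr_0^\gamma$ is at most 1. Then (26) yields
$$|\dot e_r(x)|_\mu\le(4C_0E+C)\,\omega_r(x).$$

By Step 1, $e_r(x)\to0$ as $r\to0$. Moreover $\int_0^r\omega_s\,ds/s\le\omega_r/(4\sigma)$. Hence $E\le C_0E/\sigma+C\le E/2+C$. Since $E$ is finite, $E\le2C$. ∎

### Hölder bounds up to the initial time

The next lemma uses a blow-up argument in the style of Simon [S].

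**Lemma 7.** There is $C_1\ge1$, depending only on $d,\gamma,M$, with the following property. Given $A,C_2,r_0$, there are $\delta,T_0>0$ such that the following holds for $T\le T_0$. Let $u,g$ be constant in time outside $[0,T]$, with $[u]_\gamma\le A$ and $[g]_\gamma\le1$. Suppose
$$|g(x)-\Phi_r^{u(x)}*g(x)|\le\delta r^\gamma+C_2\big(r^{\gamma_1}+\omega_r(x)\big)\qquad(0<x_0\le T,\ r\le r_0).$$
Then $[g]_\gamma\le C_1[g(0,\cdot)]_\gamma+\tfrac12$.

*Proof.* Choose $C_1\ge1$ such that the space-time seminorm of $e^{-tM_*\Delta^2}g_0$ is at most $C_1[g_0]_\gamma$, for all $M_*$ in the range of $M$.

Suppose the claim fails along $\delta_j,T_j\to0$. Then there are points with $0\le y_{j,0}\le x_{j,0}\le T_j$ and $\lambda_j=|x_j-y_j|$ such that
$$|g_j(x_j)-g_j(y_j)|>\big(C_1[g_j(0,\cdot)]_\gamma+\tfrac12\big)\lambda_j^\gamma.$$
Along a subsequence, $\lambda_j^{-\gamma}(g_j(x_j+\lambda_j\cdot z)-g_j(x_j))$ converges locally uniformly to some $\hat g(z)$ with $[\hat g]_\gamma\le1$. We may also assume
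$$x_{j,0}/\lambda_j^4\to t_*\in[0,\infty],\qquad[g_j(0,\cdot)]_\gamma\to B_*,\qquad M(u_j(x_j))\to M_*.$$
Then $\hat g(0)=0$, and $|\hat g(z)|\ge C_1B_*+\frac12$ at some $z$ with $|z|=1$ and $-t_*\le z_0\le0$. If $t_*<\infty$, then $[\hat g(-t_*,\cdot)]_\gamma\le B_*$. This already excludes $t_*=0$.

If $t_*>0$, then $\lambda_j\to0$, and the hypothesis passes to the limit. With the kernels for mobility $M_*$, (4) gives
$$|K_r*L\hat g(z)|=r^{-4}|\hat g-\Phi_r*\hat g|(z)\le C_2r^{\gamma+4\sigma-4}(z_0+t_*)^{-\sigma}$$
for all $r>0$ and $-t_*<z_0<0$. Letting $r\to0$ shows that $L\hat g=0$ on this strip.

Solutions of polynomial growth are given by the semigroup. If $t_*<\infty$, the seminorm of $\hat g$ on the strip is therefore at most $C_1B_*$. If $t_*=\infty$, starting the semigroup in the distant past shows that $\hat g$ is constant on the strip, since $\gamma<1$. Both cases are contradictions. ∎

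### Conclusion of the proof

For two mollifiers put $\rho^{\varepsilon,\vartheta}=(1-\vartheta)\rho_\varepsilon+\vartheta\tilde\rho_\varepsilon$, $\vartheta\in[0,1]$. These kernels have bounded $\|\cdot\|_{\rm op}$. Both $\varepsilon\partial_\varepsilon\rho^{\varepsilon,\vartheta}$ and $\partial_\vartheta\rho^{\varepsilon,\vartheta}$ are rescaled Schwartz functions of mean zero. Their operator norms are therefore $O(\varepsilon^{\alpha-\bar\alpha})$.

Since $\kappa<\alpha-\bar\alpha$, Lemma 5 gives, for each $\vartheta$, almost surely
$$\int_0^1\varepsilon^{-\kappa}Z'(\rho^{\varepsilon,\vartheta};\partial_\varepsilon\rho^{\varepsilon,\vartheta})\,d\varepsilon<\infty. \tag{28}$$
Hence $\sup_\varepsilon Z(\rho^{\varepsilon,\vartheta})<\infty$. The dependence on $\vartheta$ is polynomial, so this bound is uniform in $\vartheta$. Let $A$ be the least integer exceeding both this bound and $4C_1A_0$. Take $r_0,C_2$ from Lemma 6 and $\delta,T_0\le1$ from Lemma 7.

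*Existence.* Consider any of the smooth solutions $u$. Its seminorm on $[0,t]$ is continuous in $t$ and starts below $A$. As long as it is at most $A$ and $t\le T_0$, Lemma 6 applies to the constant family. Lemma 7 with $g=u/A$ then gives
$$[u]_\gamma\le C_1A_0+A/2\le3A/4.$$
By continuity and the continuation criterion, all solutions exist on $[0,T_0]$ with $[u]_\gamma\le A$. Since $|u-u_0|\le At^{1/4\cdot\gamma}$, they stay in $I_1$ for a uniform time. There they solve the unmodified equation.

*Stability.* Let $\theta$ be $\varepsilon$, or $\vartheta$, or the parameter of a segment between two initial data. Put $u'=\partial_\theta u$ and $Z'=Z'(\rho;\partial_\theta\rho)$. Since $\int\partial_v\Phi^v=0$, we have $|\partial_v\Phi_r^v*u|\le C_3Ar^\gamma$. Set
$$B=1+C_3A/\delta,\qquad\mu=[u']_\gamma+B\|u'\|_\infty+Z'.$$
We may assume $\mu>0$. The derivative part of Lemma 6 gives
$$|u'(x)-\Phi_r^{u(x)}*u'(x)|\le C_3A\|u'\|_\infty r^\gamma+\mu C_2\big(r^{\gamma_1}+\omega_r(x)\big).$$
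So Lemma 7 applies to $g=u'/\mu$, and yields
$$[u']_\gamma\le2C_1[u'(0,\cdot)]_\gamma+B\|u'\|_\infty+Z'.$$
Also $\|u'\|_\infty\le\|u'(0,\cdot)\|_\infty+T^{\gamma/4}[u']_\gamma$. Taking $BT^{\gamma/4}\le\frac12$, we obtain
$$\|u'\|_{C^\gamma}\le C\big(\|u'(0,\cdot)\|_{C^\gamma}+Z'\big). \tag{29}$$

Integrate (29) along a segment of data, and then in $\varepsilon$ using (28). This proves (3) for one mollifier.

By Lemma 5, $\int_0^1Z'(\rho^{\varepsilon,\vartheta};\partial_\vartheta\rho^{\varepsilon,\vartheta})\,d\vartheta\to0$ almost surely along $\varepsilon=2^{-j}$. By (29), the two mollifiers therefore have the same limit. The general case of (3) follows from the triangle inequality. ∎

## 6. Proof of Proposition 3

Let $\Pi_1,\Pi_2$ be the coefficients of $\mathsf b_0$ and $\mathsf b_0\mathsf b_1$ in $\Pi_0$. With $L=\partial_0+\partial_1^4$ and some constant $c$,
$$L\Pi_1=\partial_1\zeta,\qquad L\Pi_2=\partial_1(\Pi_1\zeta-c\,\partial_1\Pi_1).$$
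Put $g(k)=ik_1/(ik_0+k_1^4)$. Since $\alpha<1$, the bound (2) and Liouville's theorem force
$$\Pi_1(y)=\int(e^{iky}-1)\,g(k)\,\hat\zeta(dk).$$

Let $\varphi$ be a real Schwartz function with $\hat\varphi=1$ on $|k|\le1$ and $\hat\varphi=0$ on $|k|\ge2$. Consider
$$Y=(\varphi_r-\varphi_1)*\partial_1\Pi_2(0).$$
The equation determines $Y$, because $\hat\varphi(r\cdot k)-\hat\varphi(k)$ vanishes near 0. Define
$$m(k)=\big(\hat\varphi(r\cdot k)-\hat\varphi(k)\big)ik_1g(k),\qquad f(k,l)=\big(m(k+l)-m(l)\big)g(k).$$
The projection of $Y$ onto the second Wiener chaos does not depend on $c$. It gives
$$\mathbb EY^2\gtrsim\iint|f(k,l)+f(l,k)|^2\,|\hat\rho(\varepsilon\cdot k)\hat\rho(\varepsilon\cdot l)|^2\,(|k||l|)^{1-2\alpha}\,dk\,dl.$$

*The case $\alpha=1/2$.* Take $r=\varepsilon$. Where $|k|,|l|,|k+l|$ all lie in $[2,1/\varepsilon]$, the function $f$ agrees with a function homogeneous of degree $-5=-D$. That function equals $3i/4$ at $k=l=(0,1)$.

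Dilate a small neighbourhood of this point by $2^j$. For $C\le2^j\le1/(C\varepsilon)$ the dilates are disjoint, and each contributes at least a fixed positive amount. Hence $\mathbb EY^2\gtrsim\log(1/\varepsilon)$ for small $\varepsilon$. A uniform bound $\|\Pi_2(y)\|_2\le C|y|$ would make $\mathbb EY^2$ bounded.

*The case $\alpha\le1/4$.* Take $r=1/2$. Restrict $k+l$ to a small open set on which $|m|$ is bounded below. Restrict $k$ to large dilates of a small neighbourhood of $(1,1)$. There
$$f(k,l)+f(l,k)=m(k+l)\big(g(k)+g(l)\big).$$
This has modulus $\gtrsim|k|^{-3}$, because $g(k)+g(-k)=2k_0k_1/(k_0^2+k_1^8)$. By Fatou's lemma,
$$\liminf_{\varepsilon\to0}\mathbb EY^2\gtrsim\int_C^\infty R^{-4\alpha}\,dR=\infty.$$
This contradicts (2). It is an instance of the variance blow-up studied in [H]. ∎
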